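\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title[Dehn's Lemma for Lagrangian Tori]{Dehn's Lemma for Lagrangian Tori\\ in Symplectic 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a Lagrangian torus in a closed symplectic 4-manifold bounds an embedded solid torus as soon as it bounds holomorphic discs, for example when it is displaceable in some covering space. This classifies the Lagrangian tori in complex ball quotients up to smooth isotopy. We also prove that no sequence of Luttinger surgeries changes the diffeomorphism type of a ball quotient. Hence Auroux's question on Luttinger surgery has a negative answer for minimal surfaces of general type.
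\end{abstract}

\maketitle


\section{Introduction}

Symplectic tori in a 4-manifold are easy to knot. Etg\"u and Park \cite{ep} found infinitely many non-isotopic ones in each of infinitely many homology classes of the $K3$--surface. The corresponding problem for Lagrangian tori, which goes back to \cite{elp} and \cite{lu}, is more delicate. Vidussi \cite{v} and Fintushel and Stern \cite{fs} constructed infinitely many non-isotopic nullhomologous Lagrangian tori in certain homotopy $K3$--surfaces (see also \cite{emp}). On the other hand, Dimitroglou Rizell, Goodman and Ivrii \cite{dgi} proved that $\rr^4$, $\mathbb{CP}^2$ and $S^2\times S^2$ contain no knotted Lagrangian tori. In this paper we show that holomorphic discs rule out knotting in \emph{every}\/ closed symplectic 4-manifold: a Lagrangian torus which bounds holomorphic discs, however singular, bounds an embedded solid torus.

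The solid tori of \cite{dgi} are swept out by pieces of the leaves of a foliation by holomorphic spheres, and this is why they are embedded. (C\^ot\'e \cite{co} applies such solid tori to links in $\rr^4$.) A minimal symplectic 4-manifold which is not rational or ruled has no holomorphic spheres for a generic almost complex structure, so embeddedness must come from elsewhere. We obtain it by minimizing, among punctured spheres of positive Maslov index, the area minus a small multiple of the boundary length. If two minimizers met, their connected sum would move in a family covering the whole manifold, which it has too little energy to do. The openness argument used here is modelled on the work of Gromov \cite{gr} and McDuff \cite{mc1}, \cite{mc2} on closed spheres.

As a consequence, we classify all Lagrangian tori in compact quotients of the complex 2-ball up to smooth isotopy, and we show that these surfaces are rigid under Luttinger surgery \cite{adk}. Auroux \cite{au} asked whether two integral symplectic 4-manifolds with the same $(c_1^2,c_2,c_1\cdot[\omega],[\omega]^2)$ are always related by Luttinger surgeries. Iida \cite{ii} recently studied this question using blow-ups and the symplectic Kodaira dimension, which Luttinger surgery preserves \cite{hl}. For minimal manifolds the Kodaira dimension is determined by the four numbers, so it gives no obstruction. We show that the answer is negative for minimal K\"ahler surfaces with their canonical symplectic forms.

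The main results, Theorems~\ref{thm:main} and \ref{thm:rigid}, are stated in the next section. Section~\ref{sec:curves} collects what we need about punctured holomorphic spheres. Section~\ref{sec:least} contains the minimization argument, and in Section~\ref{sec:solid} we build the solid torus. Sections~\ref{sec:persist} and \ref{sec:luttinger} deal with Luttinger surgery. In the last section we treat some other 4-manifolds and say what is left open.


\section{Unknotted Tori and the Main Results}

We call an embedded torus $T$ in an oriented 4-manifold \emph{unknotted}\/ if it bounds a smoothly embedded $S^1\times D^2$. Up to isotopy, a solid torus is determined by its core and a loop of oriented 2-planes in the normal bundle of the core. Homotopic circles in a 4-manifold are isotopic and $S^2$ is simply-connected. Hence the isotopy class of an unknotted torus depends only on the free homotopy class of the unoriented core.

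\begin{definition}\label{def:discs}
A Lagrangian torus $T$ in $(X,\omega)$ \emph{bounds holomorphic discs}\/ if there is a constant $C$ such that, for a $C^\infty$-dense set of tame almost complex structures $J$, there is a nonconstant $J$-holomorphic disc with boundary on $T$ and area at most $C$.
\end{definition}

The terms rational and ruled will always include blow-ups.

\begin{theorem}\label{thm:main}
Let\/ $T$ be a Lagrangian torus in a closed connected symplectic\/ $4$-manifold\/ $X$. Then\/ $T$ is unknotted if any one of the following holds.
\begin{itemize}
\item[(i)] $T$ bounds holomorphic discs.
\item[(ii)] In some covering space of\/ $X$, a component of the preimage of\/ $T$ is compact and can be displaced from itself by a Hamiltonian isotopy.
\item[(iii)] $X$ is rational or ruled.
\end{itemize}
\end{theorem}

Part (iii) is an adaptation of \cite{dgi}, which we need in order to have (i) and (ii) in full generality. By a \emph{ball quotient}\/ we mean the quotient of the unit ball in $\cc^2$ by a torsion-free cocompact lattice in $PU(2,1)$, with a positive multiple of the Bergman form.

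\begin{corollary}\label{cor:classify}
Any two Lagrangian tori in a rational symplectic\/ $4$-manifold, such as\/ $E(1)$, are smoothly isotopic. If\/ $X$ is a ball quotient, then assigning to\/ $T$ the image of\/ $\pi_1(T)$ gives a bijection between smooth isotopy classes of Lagrangian tori and conjugacy classes of cyclic (possibly trivial) subgroups of\/ $\pi_1(X)$.
\end{corollary}

\begin{theorem}\label{thm:rigid}
Every symplectic\/ $4$-manifold obtained from a ball quotient\/ $X$ by a finite sequence of Luttinger surgeries is diffeomorphic to\/ $X$.
\end{theorem}

There are fifty fake projective planes with pairwise non-isomorphic fundamental groups (see \cite{py}, \cite{cs}). They are ball quotients, and we scale their forms to represent the canonical class.

\begin{corollary}\label{cor:auroux}
There are fifty minimal integral symplectic\/ $4$-manifolds with
\[
(c_1^2,\,c_2,\,c_1\cdot[\omega],\,[\omega]^2)=(9,3,-9,9),
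\]
no two of which are related by a sequence of Luttinger surgeries.
\end{corollary}

\begin{remark}
Corollary~\ref{cor:auroux} remains true if we may deform the symplectic form between surgeries. Indeed $b_2=1$ at every stage, so by Moser's theorem a deformation only rescales the form.
\end{remark}


\section{Punctured Spheres in the Complement of a Lagrangian Torus}
\label{sec:curves}

Our setting is that of \cite{cm} and \cite[\S\S2--3]{dgi}. Let $L$ be a finite disjoint union of Lagrangian tori in a closed symplectic 4-manifold $X$, and put $W=X\setminus L$. Fix a flat metric on $L$ and a Weinstein neighborhood $N=\{(q,p): |p|\le 2\delta\}\subset T^*L$, with $\omega=dp\wedge dq$. A tame almost complex structure $J$ on $W$ is \emph{admissible}\/ if
\begin{equation}\label{eq:J}
J\,\partial_{p_i}=|p|^{-1}\partial_{q_i}\qquad\text{on } N\setminus L .
\end{equation}
Then $N\setminus L$ is a negative cylindrical end over the unit cotangent bundle, with contact form $\alpha=p\,dq/|p|$. The closed Reeb orbits are the closed geodesics, and they come in $S^1$-families. Replacing $|p|$ in (\ref{eq:J}) by $\varepsilon f(|p|/\varepsilon)$, where $f>0$ is constant near $0$ and $f(r)=r$ for $r\ge1$, gives a tame structure $J^\varepsilon$ which extends over $L$. Letting $\varepsilon\to0$ is called \emph{stretching the neck}.

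By a \emph{curve}\/ we mean a nonconstant finite energy $J$-holomorphic map $u$ from a sphere with $k\ge1$ punctures to $W$. It is a \emph{plane}\/ if $k=1$. Each end converges exponentially to a closed geodesic \cite{bo}. Hence $u$ has a class in $H_2(X,L)$, an area $\omega(u)$, and a Maslov index $\mu(u)$, which is even. Let $\ell(u)$ be the total length of its asymptotic geodesics, and put
\[
\ind(u)=k-2+\mu(u),\qquad E(u)=\omega(u)-\delta\,\ell(u).
\]
We call $E(u)$ the \emph{energy}. For closed spheres we use the same formulas with $k=\ell=0$ and $\mu=2c_1$. Since $u^*d\alpha\ge0$ in $N$, Stokes' theorem gives $\omega(u)\ge2\delta\ell(u)$. Thus
\begin{equation}\label{eq:bound}
E(u)\ge\delta\,\ell(u)\qquad\text{and}\qquad E(u)\ge\omega(u)/2>0 .
\end{equation}
Every curve covers a simple curve. Passing to a $d$-fold cover multiplies $\mu$ and $E$ by $d$, and by the Riemann--Hurwitz formula the new index is at least $d$ times the old one.

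\subsection{Standard Facts}
We use the following four facts.

\smallskip
\noindent{\bf Transversality} (\cite{bo}, \cite{cm}, \cite[Ch.~3 and 6]{ms}). For generic admissible $J$, all simple curves and simple closed spheres are regular, so they form manifolds of dimension $\ind$. Moreover, on pairs of geometrically distinct simple curves with one marked point each, the evaluation map to $W\times W$ is transverse to the diagonal. It is enough to perturb $J$ in an open set met by all the curves in question, and every curve leaves $N$ by the maximum principle. Along a generic path $J_t$ the parametrized moduli spaces are manifolds, and almost every $J_t$ is generic.

In particular, for generic $J$ every curve has $\ind\ge0$, every plane has $\mu\ge2$, and planes with $\mu=2$ are simple.

\smallskip
\noindent{\bf Gluing at an interior node} (\cite[Ch.~10]{ms}; the construction takes place at the node and is unaffected by the ends). If $J$ is generic and two geometrically distinct simple curves $u,v$ intersect, then their union is a limit of simple curves whose ends are in the classes of the ends of $u$ and $v$. These have Maslov index $\mu(u)+\mu(v)$ and energy $E(u)+E(v)$.

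\smallskip
\noindent{\bf Compactness} (\cite{behwz}; see \S11.3 there for discs). Take a sequence of curves or closed spheres of bounded area, for structures which converge or which stretch the neck. A subsequence has constant homology class and converges to a holomorphic building of genus zero. Its \emph{top level}\/ lies in $W$, and its \emph{lower levels}\/ lie in the symplectization or in $T^*L$. The same holds for discs with boundary on $L$ when the neck is stretched. By (\ref{eq:bound}), $E$ takes finitely many values below any given bound, even when $J$ varies in a compact family.

\smallskip
\noindent{\bf Normal variations} (\cite[\S3]{we}). Let $Z(u)$ be the number of critical points of $u$, counted with multiplicity. The image of $du$ extends to a complex line subbundle of $u^*TW$. Relative to the flat trivialization at the ends, the quotient line bundle has degree
\begin{equation}\label{eq:degree}
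c(u)=\mu(u)/2+k-2-Z(u).
\end{equation}
An infinitesimal deformation of the unparametrized curve projects to a section $\nu$ of the quotient, its \emph{normal variation}, which solves a real-linear Cauchy--Riemann equation. The deformations with $\nu=0$ form a space of dimension $2Z(u)$. At each puncture $\nu$ has a limit in $\rr$, namely the variation of the asymptotic geodesic in its $S^1$-family.

\subsection{Three Lemmas}

\begin{lemma}\label{lem:zeros}
Let\/ $\nu\ne0$ be a normal variation whose limit vanishes at exactly\/ $b$ punctures. Then the zeros of\/ $\nu$ are isolated and positive, and their number is at most\/ $c(u)-b$, with equality if\/ $b=0$.
\end{lemma}

\begin{proof}
The first claim is the similarity principle. At a puncture, $\nu$ has the winding number of an eigenfunction of the asymptotic operator (see \cite{we}). Along the trivial cylinder $q=(t,0)$, $p=(e^s,0)$, use the normal coordinates $x=q_2$ and $y=p_2/|p|$. By (\ref{eq:J}) the linearized equation is
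\[
x_t=y_s+y,\qquad y_t=-x_s .
\]
A solution of frequency $\kappa$ in $t$ which grows like $e^{\lambda s}$ has $\lambda(\lambda+1)=\kappa^2$. For $\kappa=0$ we get $\lambda=0$ or $-1$, and neither solution decays as $s\to-\infty$. For $\lambda>0$ the function $y+ix$ winds positively. So a puncture with nonzero limit contributes nothing to the degree $c(u)$, while a puncture with zero limit contributes like a zero of positive order.
\end{proof}

\begin{lemma}\label{lem:immersed}
{\rm (i)} For any admissible\/ $J$, an immersed curve with\/ $\mu\ge2$ is regular.

\noindent{\rm (ii)} Let\/ $\M$ be a manifold of simple\/ $J$-curves whose tangent spaces consist of all infinitesimal deformations. Then immersed curves are dense in\/ $\M$.
\end{lemma}

\begin{proof}
(i) This is automatic transversality, as in \cite{hls} and \cite{we}. By Lemma~\ref{lem:zeros}, a normal variation which vanishes at all $k$ punctures and at $\mu/2-1$ given points is zero. So the space of deformations has dimension at most $k+\mu-2=\ind$.

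(ii) Near a given member of $\M$, write the curves as graphs over a small embedded piece of it. This defines a smooth map from an open subset of $\M$ to a space of functions, which is injective by unique continuation. By the constant rank theorem, its differential is injective wherever its rank is locally maximal. The differential is a restriction of $\nu$, so $Z=0$ at such points.
\end{proof}

\begin{lemma}\label{lem:building}
Let\/ $u_1,\dots,u_r$ be the nonconstant top level components of a limit of curves or closed spheres with invariants\/ $\mu$, $E$ and\/ $\ind$. Then\/ $\sum\mu(u_i)=\mu$, and the following hold.
\begin{itemize}
\item[(i)] If no neck is stretched, then\/ $\sum E(u_i)\le E$. Suppose that equality holds and that the\/ $k$ ends of the building lie over distinct simple geodesics. Then the lower levels lie in the trivial cylinders over these geodesics, and the ends of each\/ $u_i$ lie over distinct ones among them. If also\/ $r=1$, there are no lower levels.
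\item[(ii)] If there are\/ $n$ nodal points on the\/ $u_i$, then\/ $n+\sum\ind(u_i)\le\ind$. Equality forces all nonconstant lower components to be cylinders.
\item[(iii)] For a limit of planes, at least one\/ $u_i$ is a plane. The same is true for a limit of nonconstant discs. For a limit of closed spheres which has a lower level, at least two\/ $u_i$ are planes.
\end{itemize}
\end{lemma}

\begin{proof}
The classes of the $u_i$ in $H_2(X,L)$ add up to the class of the sequence, so $\mu$ and $\omega$ are additive.

(i) The integral of $d\alpha$ over the lower levels is $\sum\ell(u_i)-\ell\ge0$, which gives the inequality. If the integral vanishes, every connected piece of the lower levels covers a trivial cylinder. Such a piece has a negative end, and it has only one because the geodesics are distinct. As the genus is zero, the piece is attached at most once to each $u_i$. If $r=1$ it is therefore an unbranched trivial cylinder, and stability excludes levels made of these.

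(ii) Cut the domain along the circles which degenerate to nodes or to Reeb orbits. Closed geodesics are not contractible in $L$, so the lower levels contain no planes. By exactness they contain no nonconstant closed spheres. Hence every piece other than the $u_i$ has Euler characteristic $\chi\le0$. Now add up $\ind=\mu-\chi$ over the pieces.

(iii) Cut only along the Reeb orbits. The pieces form a tree. A leaf which does not contain the original puncture or boundary contains a plane, and this plane must lie in the top level.
\end{proof}


\section{Curves of Least Energy}
\label{sec:least}

In this section $L=T$ is a single torus. We assume that $J$ is generic, that $W$ contains no closed $J$-sphere, and that there is a curve with $\mu\ge2$. Let $e>0$ be the least energy of a curve with $\mu\ge2$, and call a curve \emph{minimal}\/ if it has $\mu\ge2$ and energy $e$. We allow any number of punctures here. The next lemma is the main step of the paper.

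\begin{lemma}\label{lem:gap}
Every simple curve with\/ $\mu\ge4$ has energy greater than\/ $2e$.
\end{lemma}

\begin{proof}
Let $u_0$ have least energy among the simple curves with $\mu\ge4$, and suppose that $E(u_0)\le2e$. Let $k$ be its number of punctures and put $n=\mu(u_0)/2-2\ge0$.

\smallskip
\emph{Step 1: A two-parameter family.} Let $\M$ be the space of simple curves with $n$ distinct marked points, having the same homology class and classes of ends as $u_0$. It is a manifold of dimension $k+4n+2$. Evaluation at the punctures and marked points gives a map
\[
{\rm ev}:\M\longrightarrow (S^1)^k\times W^n .
\]
A vector in $\ker d({\rm ev})$ has a normal variation $\nu$ which vanishes at the $k$ punctures and the $n$ marked points. Since $c(u)=n+k-Z(u)$, Lemma~\ref{lem:zeros} shows that
\begin{equation}\label{eq:dichotomy}
\text{either $\nu=0$, or $u$ is immersed and $\nu$ has no other zeros.}
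\end{equation}
At an immersed curve, such a vector is therefore determined by the value of $\nu$ at any one unmarked point. So the kernel has dimension exactly 2, and ev is a submersion there.

By Lemma~\ref{lem:immersed}(ii), the immersed curves in $\M$ map onto a nonempty open set. In this set choose a regular value $(\gamma_1,\dots,\gamma_k,x_1,\dots,x_n)$ of ev, with the geodesics $\gamma_i$ geometrically distinct and the points $x_j$ distinct. Its preimage $M$ is a 2-manifold which contains an immersed curve.

Call a simple curve \emph{special}\/ if it has $\mu=2$ and its ends lie over distinct ones among the simple geodesics underlying the $\gamma_i$. Simple curves with $\mu=2$ and $k'$ ends form $k'$-manifolds. By Sard's theorem we may therefore choose the $\gamma_i$ so that there are only countably many special curves.

\smallskip
\emph{Step 2: Its limits.} Take a sequence in $M$ converging to a building with top components $u_1,\dots,u_r$. None of them is closed, and $\sum E(u_i)\le E(u_0)$.

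Suppose that some $u_i$ covers a simple curve with $\mu\ge4$. That curve has energy at least $E(u_0)$. So $r=1$, $u_1$ is simple, and equality holds in Lemma~\ref{lem:building}(i). Thus there are no lower levels. The marked points cannot collide or escape, because they map to the distinct points $x_j$. The limit therefore lies in $M$.

Otherwise each $u_i$ with $\mu(u_i)>0$ covers a simple curve with $\mu=2$. Since $\sum\mu(u_i)\ge4$, the degrees of these covers add up to at least 2, so their energies add up to at least $2e\ge E(u_0)$. Hence there are no other top components, and equality holds in Lemma~\ref{lem:building}(i) again. It follows that every $u_i$ covers a special curve, and that the lower levels lie in the trivial cylinders over the $\gamma_i$.

\smallskip
\emph{Step 3: The set it covers.} Let $S\subset W$ be the closure of the union of the curves in $M$. By Step~2, every point of $S$ lies on a curve in $M$ or on a special curve. Also $S\ne W$. To see this, choose a unit covector $(q,p)$ which lies on none of the Reeb orbits $\gamma_i$. If $S$ contained $(q,\varepsilon p)$ for all small $\varepsilon$, then some limit of curves in $M$ would have a lower level or an asymptotic orbit passing over $(q,p)$, contrary to Step~2.

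Let $\Phi$ be the evaluation map from the universal curve over $M$, which is a 4-manifold, to $W$. By (\ref{eq:dichotomy}), $d\Phi$ has rank 4 at the unmarked points of immersed curves. At all other points every normal variation tangent to $M$ vanishes, so $d\Phi$ has rank at most 2. Thus $S$ has nonempty interior, and its frontier lies in the union of the special curves and the set $\Phi(\{\operatorname{rank}d\Phi\le2\})$. This last set has Hausdorff dimension at most 2 by \cite[Theorem 3.4.3]{fe}. A closed set of Hausdorff dimension at most 2 cannot separate the connected 4-manifold $W$. Hence $S=W$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:minimal}
The minimal curves are planes with\/ $\mu=2$. Distinct ones are disjoint, and they form a compact\/ $1$-manifold.
\end{lemma}

\begin{proof}
A minimal curve is simple, since otherwise the underlying curve would have $\mu\ge2$ and less energy. It has $\mu=2$ by Lemma~\ref{lem:gap}. If two distinct minimal curves intersected, gluing would give a simple curve with $\mu=4$ and energy $2e$. This also contradicts Lemma~\ref{lem:gap}.

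The moduli space of a minimal curve with $k$ punctures has dimension $k$ and consists of minimal curves. By Lemma~\ref{lem:immersed}(ii) it contains an immersed curve $u$, and $c(u)=k-1$. By Lemma~\ref{lem:zeros}, the map sending a normal variation of $u$ to its $k$ limits is injective, hence bijective. Choose $\nu$ with all limits nonzero. It has $k-1$ zeros, all positive, and any such zero would force the nearby curves in the direction of $\nu$ to meet $u$. Therefore $k=1$.

Finally, a limit of minimal planes has a component with $\mu\ge2$, whose energy is at least $e$. By Lemma~\ref{lem:building}(i) this component is the whole limit.
\end{proof}


\section{Unknottedness: The Solid Torus}
\label{sec:solid}

\begin{definition}\label{def:good}
An embedded solid torus $V$ with $\partial V=T$ is \emph{good}\/ if it is fibred over $S^1$ by symplectic discs, and there are Weinstein coordinates $(\theta,t)\in(\rr/\zz)^2$, $(I,s)\in\rr^2$ near $T$ in which
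\[
\omega=dI\wedge d\theta+ds\wedge dt,\qquad V=\{s=0,\ I\le0\},
\]
and the discs are the level sets of $t$.
\end{definition}

\begin{lemma}[cf.\ \S5 of \cite{dgi}]\label{lem:solid}
Let\/ $J$ be generic, and let\/ $\M$ be a compact component of the space of planes with\/ $\mu=2$ whose members are pairwise disjoint. Then these planes are embedded, each geodesic in their\/ $S^1$-family is the end of one of them, and\/ $T$ bounds a good solid torus.
\end{lemma}

\begin{proof}
Since $2Z(u)\le\dim\M=1$, each $u\in\M$ is immersed, and $c(u)=0$. By Lemma~\ref{lem:zeros} its normal variation has no zeros and has a nonzero limit. Hence the universal curve over $\M$, an open solid torus, immerses in $W$, and $\M$ covers the circle of geodesics. The immersion is injective, because a double point of one plane would persist as an intersection with its neighbors.

Let $A\cong T^2\times(-\infty,0]$ be the union of the trivial half-cylinders over the geodesics in the family. By compactness of $\M$ and exponential convergence, the part of the solid torus lying far down the end is $C^1$-close to a connected covering of $A$. It is embedded and $A$ is a two-sided hypersurface, so the sheets of the covering are linearly ordered. Thus there is only one sheet.

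Now cut off, so that further down the end each plane equals its trivial half-cylinder. This is a $C^1$-small change, so the planes remain symplectic and their union remains embedded. Near $T$ the union is $T\times\{\text{a ray}\}$, and its closure is a solid torus with boundary $T$. Choose coordinates in which the geodesics are the $\theta$-circles and $I<0$ on the ray. Bending the ray near the origin onto the negative $I$-axis, with $I$ monotone along it, makes the solid torus good.
\end{proof}

\begin{lemma}\label{lem:ruled}
Suppose that\/ $X$ contains a symplectic sphere of square zero, with class\/ $F$, and let\/ $J$ be generic. Then some building in the class\/ $F$ contains two planes with\/ $\mu=2$ which are disjoint from all closed\/ $J$-spheres in the class\/ $F$. Moreover, $T$ bounds a good solid torus.
\end{lemma}

\begin{proof}
We follow \cite{dgi}. Call the closed $J$-spheres in $W$ of class $F$ \emph{fibers}. For a generic tame structure on $X$, a sphere in the class $F$ passes through any prescribed point \cite{mc1}. Stretch the neck. If the point lies on $T$, then by Lemma~\ref{lem:building}(ii) and (iii) the limit contains two planes of index 1. They miss every fiber, since $F^2=0$ and intersections are positive. If the point lies in $W$, then the limit is a fiber or all its top components have index at most 1. Components of index at most 1 sweep out a set of measure zero, so the union of the fibers is dense.

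Let $\mathcal P$ be the set of planes with $\mu=2$ which miss every fiber. It is a nonempty union of components of the moduli space. Suppose that two distinct members meet at $x$. Fibers through points tending to $x$ converge to a building with a component through $x$, and this component has an isolated intersection with one of the two planes. Then some fiber meets that plane, which is impossible. So the members of $\mathcal P$ are disjoint.

Take a component of $\mathcal P$ of least energy. By Lemma~\ref{lem:building}(ii) and (iii), a limit of its members contains a plane of index 1, which lies in $\mathcal P$ by positivity of intersections. By Lemma~\ref{lem:building}(i) this plane is the whole limit. So the component is compact, and Lemma~\ref{lem:solid} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(iii) The case of $\mathbb{CP}^2$ follows from \cite[Theorem A]{dgi}, by which every Lagrangian torus is isotopic to the Clifford torus. All other cases follow from Lemma~\ref{lem:ruled}.

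\smallskip
(i) We may assume that $X$ is not rational or ruled. Suppose first that $X$ is minimal, and let $J$ be generic. A simple closed $J$-sphere would have $c_1\ge1$. Perturbing it and smoothing its double points would give a connected embedded symplectic surface with $c_1\ge1$. In a manifold which is not rational or ruled, such a surface is an exceptional sphere \cite[Corollary 1.5]{ms2}. So there are no closed $J$-spheres.

Approximate the structures $J^\varepsilon$ by structures as in Definition~\ref{def:discs} and let $\varepsilon\to0$. By Lemma~\ref{lem:building}(iii) we obtain a $J$-plane, and it has $\mu\ge2$. By Lemmas~\ref{lem:minimal} and \ref{lem:solid}, $T$ bounds a good solid torus.

If $X$ is not minimal, take a maximal collection of disjoint exceptional spheres and stretch the neck for their classes. The index is zero, so by Lemma~\ref{lem:building}(ii) and (iii) the limits have no lower levels and no nodes. By adjunction and positivity of intersections they are disjoint exceptional spheres in $W$. Blow them down, using the $U(2)$-invariant K\"ahler models. We get a minimal manifold $X_0\supset T$ \cite{mc1} and a map $X\to X_0$ which is a complex blow-up over finitely many balls and a symplectomorphism elsewhere.

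Choose $J$ on $X_0\setminus T$ generic among the structures which are standard on the balls, and pull it back to $X\setminus T$. As above, the discs give a plane in $X\setminus T$, which projects to a plane in $X_0\setminus T$. Hence $T$ bounds a solid torus in $X_0$. We push it off the centers of the balls and lift it to $X$.

\smallskip
(ii) This reduces to (i) by the argument of Gromov \cite{gr}, with the energy bound of \cite{ch} and \cite{oh}. Lift a generic tame $J$ on $X$ to the covering space, where it is geometrically bounded. Consider null-homotopic discs with boundary on the lifted torus and one boundary point fixed, which solve the Cauchy--Riemann equation with a one-parameter family of perturbations built from the displacing Hamiltonian. They form a 1-manifold with one boundary point, and there are none for large parameters. So bubbling occurs, with area bounded by the Hofer norm of the Hamiltonian. Every $J$-sphere has $c_1\ge1$, so if all the bubbles were spheres the principal component would have negative index. Hence some bubble is a disc, and we project it to $X$.
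\end{proof}

\begin{lemma}\label{lem:cyclic}
The covering space of a ball quotient corresponding to an infinite cyclic subgroup is symplectomorphic to\/ $T^*S^1\times\cc$.
\end{lemma}

\begin{proof}
A generator is loxodromic. In the Siegel domain $\{\operatorname{Im}z_1>|z_2|^2\}$, with K\"ahler potential $-\log(\operatorname{Im}z_1-|z_2|^2)$, we may write it as $(z_1,z_2)\mapsto(e^{c}z_1,e^{c/2+ia}z_2)$ with $c>0$. Put $\log z_1=x+iy$, $\zeta=z_2/\sqrt{z_1}$, $\theta=\arg\zeta$ and $h=(\sin y-|\zeta|^2)^{-1}$. Then $\log h$ is a potential, so up to a constant factor
\[
\omega=dP\wedge dx+dI\wedge d\theta,\qquad P=h\cos y,\quad I=2h|\zeta|^2 .
\]
Since $(P,1+I/2)=h(\cos y,\sin y)$, the map $(x,P,2\sqrt h\,\zeta)$ is a symplectomorphism onto $T^*\rr\times\cc$. Replace $\theta$ by $\theta-ax/c$ and $P$ by $P+aI/c$. The form is unchanged, and the generator becomes the translation $x\mapsto x+c$.
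\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classify}]
The first statement follows from Theorem~\ref{thm:main}(iii), since rational manifolds are simply-connected. If $X$ is a ball quotient, every abelian subgroup of $\pi_1(X)$ is trivial or infinite cyclic. So every Lagrangian torus lifts to a cover as in Lemma~\ref{lem:cyclic}, where compact sets are displaceable. By Theorem~\ref{thm:main}(ii) it is unknotted, and the core generates the image of $\pi_1(T)$. Conversely, any embedded circle has a neighborhood symplectomorphic to a neighborhood of $S^1\times\{0\}$ in $T^*S^1\times\cc$, and this contains the Lagrangian torus $S^1\times\{|z|=\varepsilon\}$.
\end{proof}


\section{Persistence of Planes}
\label{sec:persist}

After one Luttinger surgery, Lemma~\ref{lem:cyclic} no longer applies. In order to iterate, we need a substitute for displaceability. In this section $Y$ is a closed symplectic 4-manifold with $\pi_2(Y)=0$, so there are no closed holomorphic spheres. Each torus carries a fixed flat metric and Weinstein chart, and we shrink $\delta$ when necessary.

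\begin{definition}
A Lagrangian torus $T\subset Y$ is \emph{compressible}\/ if, for some admissible $J$ on $Y\setminus T$, there is an immersed $J$-plane with $\mu=2$.
\end{definition}

By Lemma~\ref{lem:immersed}(i) we may take $J$ generic. So by Lemmas~\ref{lem:minimal} and \ref{lem:solid}, a compressible torus bounds a good solid torus.

\begin{lemma}\label{lem:path}
If\/ $T$ is compressible, then every generic\/ $J$ has a curve with\/ $\mu\ge2$, and the least energy\/ $e$ of such a curve does not depend on\/ $J$.
\end{lemma}

\begin{proof}
Join two generic structures by a generic path $J_t$, and let $e(t)\in(0,\infty]$ be the least energy for $J_t$. By compactness and Lemma~\ref{lem:building}(i), $e(t)$ is lower semicontinuous and takes finitely many values below any bound. It is thus enough to show that a curve $u$ realizing a finite value $e(t_0)$ is regular, since it then persists for $t$ near $t_0$.

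The curve $u$ is simple, so it is a point of the parametrized moduli space. No open subset of this space lies in the slice $t=t_0$. Indeed, by Lemma~\ref{lem:immersed} such a subset would contain a regular curve, at which $t$ is a submersion. Hence $u$ is a limit of curves for generic structures $J_{t_j}$ with $t_j\to t_0$. These curves are minimal by lower semicontinuity, so they are embedded planes with $\mu=2$. A simple curve which is a limit of embedded ones has no critical points, by positivity of local self-intersections \cite[Appendix E]{ms}. So $u$ is regular by Lemma~\ref{lem:immersed}(i).
\end{proof}

The next lemma rests on the principle that rigid curves of genus zero do not break along Lagrangian tori, which is used for closed spheres in \cite{hl}.

\begin{lemma}\label{lem:avoid}
Let\/ $L\subset Y$ be a disjoint union of Lagrangian tori, one of which, $T$, is compressible. For every generic\/ $J$ on\/ $Y\setminus L$ there is an immersed plane asymptotic to\/ $T$ with\/ $\mu=2$ and area at most\/ $2e$.
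\end{lemma}

\begin{proof}
Extend $J$ over $L\setminus T$ by $J^\varepsilon$, approximate by generic structures on $Y\setminus T$, and let $\varepsilon\to0$. By Lemma~\ref{lem:path} each of these structures has minimal planes, of area at most $2e$. Passing to a subsequence, we may assume that their ends lie in one family of geodesics. There are only countably many simple $J$-curves of index 0, so we can choose a geodesic $\gamma$ in this family which underlies no end of such a curve. By Lemma~\ref{lem:solid} we may take the planes to be asymptotic to $\gamma$.

By Lemma~\ref{lem:building}(ii) and (iii), the limit consists of one plane of index 1, top components of index 0, and lower cylinders. A cylinder in the symplectization with one positive and one negative end joins geodesics of equal length, so it is trivial. Hence some top component is asymptotic to $\gamma$, and by the choice of $\gamma$ it is the plane. It is immersed because $2Z\le1$.
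\end{proof}

\begin{corollary}\label{cor:persist}
{\rm (i)} If\/ $T$ is compressible, then an immersed plane with\/ $\mu=2$ still exists after any Luttinger surgery supported away from\/ $T$.

\noindent{\rm (ii)} If a component of the preimage of\/ $T$ in a finite cover is compressible, with the lifted metric and chart, then so is\/ $T$.
\end{corollary}

\begin{proof}
(i) By Lemma~\ref{lem:avoid} some plane misses the surgery torus. Up to a symplectomorphism supported near that torus, the surgery can be done in a neighborhood which is disjoint from the plane \cite{adk}.

(ii) Lift a generic $J$ on $Y\setminus T$, and approximate the lift by generic structures on the complement of the full preimage of $T$. By Lemmas~\ref{lem:avoid} and \ref{lem:building}(iii), the lift has a plane. This projects to a $J$-plane, and we apply Lemmas~\ref{lem:minimal} and \ref{lem:solid}.
\end{proof}


\section{Rigidity: Luttinger Surgery on Ball Quotients}
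\label{sec:luttinger}

We recall the surgery of \cite{lu} and \cite{adk} in a form which does not depend on coordinates. Given $v\in H_1(T;\zz)$, choose a multivalued function $F(p)$ on an annulus around $p=0$ which increases by $\langle p,v\rangle$ after one turn. Remove a Weinstein neighborhood of $T$ and reglue it by $(q,p)\mapsto(q+dF(p),p)$. Two choices of $F$ differ by a function which extends over the disc, so they give symplectomorphic results.

\subsection{Surgery Along a Good Solid Torus}
Let $T$ bound a good solid torus $V$, and extend it to $V^+=V\cup\{s=0,\ 0\le I<2\eta\}$ with $\eta$ small. The characteristic foliation of $V^+$ is transverse to the symplectic discs. Hence $V^+$ is the mapping torus of an area preserving map $\psi$ of an open disc $(D,\sigma)$, supported in the inner disc $D^-$ bounded by $\{I=-\eta\}$. It has a neighborhood
\[
U=V^+\times(-\varepsilon,\varepsilon),\qquad\omega=\sigma+ds\wedge dt,
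\]
extending the Weinstein chart. Choose $G(I)$ equal to $I$ for $I\le-\eta$ and to $0$ for $I\ge\eta$, and put $\chi=G'$. For a suitable $F$, the surgery with $v=(a,b)$ cuts $U$ along $\{s=0,\ |I|\le\eta\}$ and reglues by the time-one map $\Lambda$ of the Hamiltonian $aG(I)+b\,s\chi(I)$. We extend $\Lambda$ by the identity.

\begin{lemma}\label{lem:surgery}
Let\/ $Y'$ be obtained from\/ $Y$ by this surgery.
\begin{itemize}
\item[(i)] There is a diffeomorphism\/ $Y'\cong Y$ equal to the identity outside\/ $U$.
\item[(ii)] There is a number\/ $d_0$ with the following property. If\/ $\bar Y\to Y$ is a finite cover in which every component of the preimage of\/ $V$ has degree at least\/ $d_0$, then\/ $\bar Y$ is symplectomorphic to a finite cover of\/ $Y'$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On $V^+$, the map $\Lambda$ translates the torus $\{I={\rm const}\}$ by $\chi(I)(a,b)$. The translations of the collar extend to a smooth $T^2$-action on the solid torus. Hence $\Lambda|_{V^+}$ is isotopic to the identity with compact support.

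(ii) Extend $\chi$ by 1 over $D^-$. The time-one map $h$ of $b\,s\chi$ is then defined on all of $U$, and it acts on $D^-$ as a power of $\psi$. Cutting off the Hamiltonian in $s$ shows that regluing by $h$ has no effect. We may therefore replace $\Lambda$ by $h^{-1}\Lambda$. This map fixes $s$ and $t$, and acts on $D$ by
\[
\phi=\tau^a\psi^{m},
\]
where $m=\pm b$ and $\tau$ is the twist of the annulus $\{|I|\le\eta\}$ generated by $G$. Regluing by $\phi$ lifts to $\bar Y$ and produces a cover of $Y'$. So it suffices to show that, on the $d$-fold cover $U_d=V_d\times(-\varepsilon,\varepsilon)$ with $d$ large, $\phi$ agrees near $s=0$ with a compactly supported symplectomorphism. Applying that symplectomorphism on one side of $s=0$ undoes the regluing.

Write $V_d=D\times[0,d]/(z,d)\sim(\psi^dz,0)$. Consider paths $(g_t)_{0\le t\le d}$ of compactly supported Hamiltonian diffeomorphisms of $D$, constant near the ends, such that
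\begin{equation}\label{eq:ends}
g_0\psi^d=\psi^dg_d .
\end{equation}
If $H_t$ generates the path, with the appropriate sign convention, then
\[
(z,t,s)\longmapsto\big(g_tz,\ t,\ s+H_t(g_tz)\big)
\]
is a symplectomorphism of $V_d\times\rr$. A family of such paths gives an isotopy, which is generated by functions vanishing near the boundary of $V_d$ because $H^1_c(V_d)=0$. If $|H_t|<\varepsilon/2$ throughout the family, we can cut off the isotopy inside $U_d$ without changing it near $s=0$. So we must join the constant path ${\rm id}$ to the constant path $\phi$ by such a family.

Choose a Hamiltonian isotopy $\psi_y$, $0\le y\le1$, from the identity to $\psi$, supported in $D^-$. The map $\phi^y=\tau^a\psi_y^m$ commutes with $\psi_y$. Choose paths $\phi^y_x$, $0\le x\le1$, from the identity to $\phi^y$, depending smoothly on $y$. Let $g^{x,y}$ be the path which runs back from $\phi^y_x$ to the identity, and then along the conjugate path to $\psi_y^{-d}\phi^y_x\psi_y^d$. We move in three stages.
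\begin{itemize}
\item The paths $g^{x,1}$ satisfy (\ref{eq:ends}). They join the constant path ${\rm id}$ to the loop $g^{1,1}$, which is based at $\phi$.
\item The paths $\phi\,(\phi^y)^{-1}g^{1,y}$ are loops based at $\phi$, so they also satisfy (\ref{eq:ends}). We let $y$ decrease from 1 to 0.
\item For $y=0$ the loop goes out and back along one path. We contract it to the constant path $\phi$.
\end{itemize}
Conjugation and left multiplication do not change the sup norm of a Hamiltonian. When the paths are spread over $[0,d]$, we therefore have $|H_t|\le C/d$ with $C$ independent of $d$.
\end{proof}

\subsection{Surgeries Along Null-homotopic Tori}
Let $\mathcal C$ be the class of symplectic manifolds obtained from a ball quotient by finitely many successive Luttinger surgeries, each along the boundary of a good solid torus with null-homotopic core. By Lemma~\ref{lem:surgery}(i) its members are diffeomorphic to ball quotients. The neighborhoods $U$ lift homeomorphically to every cover, so $\mathcal C$ is closed under finite covers.

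\begin{lemma}\label{lem:class}
Every Lagrangian torus\/ $T$ in a manifold\/ $Y\in\mathcal C$ is compressible, for any choice of flat metric and Weinstein chart.
\end{lemma}

\begin{proof}
Let $X=Y_0,Y_1,\dots,Y_n=Y$ be the successive manifolds. Here $Y_j$ is obtained by replacing a compact neighborhood $U_j\subset Y_{j-1}$ of a null-homotopic solid torus by $U'_j$. Let $\Gamma\subset\pi_1(X)$ be a maximal cyclic subgroup containing the image of $\pi_1(T)$, and let $\hat Y_j$ be the corresponding covers.

Let $K_n\subset\hat Y_n$ be a compact neighborhood of a lift of $T$. Given $K_j\subset \hat Y_j$, call a lift of the $j$-th surgery \emph{near}\/ if the corresponding lift of $U'_j$ meets $K_j$. There are finitely many of these. Define $K_{j-1}\subset\hat Y_{j-1}$ by removing the near lifts of $U'_j$ from $K_j$ and adding the corresponding lifts of $U_j$. By Lemma~\ref{lem:cyclic}, the compact set $K_0$ lies in the interior of a product
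\[
\Omega=A\times B\subset T^*S^1\times\cc
\]
of a compact annulus and a closed disc.

The group $\Gamma$ is the centralizer of its generator, so it is closed in the profinite topology of the residually finite group $\pi_1(X)$. Hence $\Omega$ embeds in an intermediate finite cover $\bar X$. The corresponding cover $\bar Y$ of $Y$ is obtained from $\bar X$ by the near surgeries together with the remaining lifts, which we call \emph{far}. By construction, the region of a far surgery is disjoint from the lifted torus $\bar T$ and from the regions of all near surgeries of the same or a later stage. So we may do the near surgeries first. This replaces $\Omega$ by some $\Omega^\circ\supset\bar T$ and gives a manifold $Y^\circ$. We then reach $\bar Y$ by surgeries supported away from $\bar T$. All these manifolds are diffeomorphic to $\bar X$. By Corollary~\ref{cor:persist}, it is enough to prove that $\bar T$ is compressible in $Y^\circ$.

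Embed $A$ in $T^2$ and $B$ in $S^2$, and replace $\Omega\subset T^2\times S^2$ by $\Omega^\circ$. On the complement of $\bar T$ take $J$ to be the product structure outside $\Omega^\circ$ and generic inside. The only simple curves of genus zero missing the interior of $\Omega^\circ$ are spheres $\{x\}\times S^2$, which are regular. Lemma~\ref{lem:ruled} gives a building in their class containing two planes with $\mu=2$, both disjoint from $\{x\}\times S^2$ for $x\notin A$. The building has intersection number 1 with each of the mutually homologous holomorphic tori $T^2\times\{z\}$, $z\notin B$. So one of the two planes misses all of these tori, and it lies in $\Omega^\circ$. It is immersed because $2Z\le1$. Extending $J|_{\Omega^\circ}$ over $Y^\circ$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We show by induction on the number of surgeries that each manifold $Y$ in the sequence is diffeomorphic to $X$ and has a finite cover in $\mathcal C$. Suppose that this holds for $Y$, and let $Y'$ be obtained by surgery along $T\subset Y$. By Lemma~\ref{lem:class} and Corollary~\ref{cor:persist}(ii), $T$ is compressible. So it bounds a good solid torus $V$, and $Y'\cong Y$ by Lemma~\ref{lem:surgery}(i).

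If the core of $V$ is null-homotopic, we lift the surgery to the given cover of $Y$ and obtain a cover of $Y'$ in $\mathcal C$. Otherwise the core has infinite order. By residual finiteness $Y$ has a further finite cover, regular over $Y$ and still in $\mathcal C$, such that the core has order at least $d_0$ in the deck group. By Lemma~\ref{lem:surgery}(ii) this cover is symplectomorphic to a cover of $Y'$.
\end{proof}


\section{Applications to Other Symplectic 4-Manifolds}
\label{sec:other}

In several other aspherical manifolds, Theorem~\ref{thm:main} takes the purely topological form of the loop theorem.

\begin{theorem}\label{thm:other}
Let\/ $X$ be\/ $T^4$ with a linear symplectic form, or a product of two closed surfaces of positive genus with a product form. A Lagrangian torus\/ $T\subset X$ is unknotted if and only if\/ $\pi_1(T)\to\pi_1(X)$ is not injective. In particular, every nullhomologous Lagrangian torus in\/ $T^4$ is unknotted.

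In any closed K\"ahler surface of nonpositive sectional curvature, every null-homotopic Lagrangian torus is unknotted.
\end{theorem}

\begin{proof}
An unknotted torus is never $\pi_1$-injective. Conversely, if $\pi_1(T)\to\pi_1(X)$ has a kernel, then its image lies in an infinite cyclic subgroup. The universal cover of $X$ is symplectomorphic to $\rr^4$ in such a way that a generator of this subgroup acts by a translation. For a product we see this factor by factor, since a cylinder whose two ends have infinite area is symplectomorphic to $T^*S^1$. Thus $T$ lifts to $T^*S^1\times\cc$, and Theorem~\ref{thm:main}(ii) applies. For the last statement, the universal cover is symplectomorphic to $\rr^4$ by \cite{mc3}.
\end{proof}

\begin{remark}
In a simply-connected manifold all unknotted tori are isotopic. So in any family of pairwise non-isotopic Lagrangian tori, such as those of \cite{fs} and \cite{v}, at most one member bounds holomorphic discs or is displaceable.
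\end{remark}

\begin{remark}
Our isotopies are smooth, and we do not know whether they can be made Lagrangian in general. Nor do we know whether every nullhomologous Lagrangian torus in a K\"ahler $K3$--surface bounds holomorphic discs. By Theorem~\ref{thm:main}, this would imply that all such tori are isotopic, in contrast with the symplectic tori of \cite{ep}. Finally, Theorem~\ref{thm:rigid} depends on the fundamental group, and it leaves Auroux's question open for minimal simply-connected manifolds.
\end{remark}


\end{document}
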